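\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sg}{sg}

\title{Reconstructing an Infinite Graph by Random Coin Tossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A coin is placed at every vertex of an infinite graph, with independent biases drawn from a law without atoms. A lazy random walker tosses the coin at each of its positions, and an observer is shown the heads and tails and nothing else. We prove that if the graph is a recurrent reversible (unimodular) random graph of polynomial growth, then this one binary sequence almost surely determines the graph up to isomorphism, together with every bias. The biases may be arbitrarily small, and a single decoder works for all such graphs. Examples include planar percolation clusters, uniform spanning trees and the uniform infinite planar quadrangulation. The main step holds for transient graphs too: an observer who knows the graph and the coins can follow the walker forever, with an error that does not grow. Thus the phase transition found by Levin, Pemantle and Peres for one biased coin has no counterpart when all the coins are biased. Reconstruction can fail if recurrence, polynomial growth, laziness or the absence of atoms is dropped.
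\end{abstract}

\section{Introduction.}

Put a coin on every vertex of an infinite graph $G$. A toss of the coin at $x$ takes the values $\pm1$, and its mean $\theta_x$ is the \emph{bias} of that coin. A random walk $\{S_t\}$ moves on $G$, and at time $t$ the coin at $S_t$ is tossed, with outcome $X_t$. An observer sees $X=(X_1,X_2,\ldots)$ but not the walk. What can be learned from $X$? Harris and Keane \cite{HK} studied one biased coin among fair ones, and Levin and Peres \cite{LP} extended their result on the line as follows.

\medskip\noindent
{\sc Theorem A} (\cite{HK,LP}). \emph{For simple random walk on $\Z$ with finitely many biased coins, $X$ almost surely determines the biases up to translation and reflection.}

\medskip
Levin, Pemantle and Peres showed how quickly this breaks down when returns become less frequent. Suppose that only the coin at the starting point is biased, and let $u_n$ be the probability of being there at time $n$.

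\medskip\noindent
{\sc Theorem B} (\cite{LPP}). \emph{
\begin{description}
\item{(i)} If $u_n=O(1/n)$, as for lazy random walk on $\Z^2$, then for every bias the law of $X$ is equivalent to that of fair coin tossing.
\item{(ii)} There are recurrent chains for which the two laws are equivalent when the bias is small and singular when it is large.
\end{description}}

\medskip
In these theorems the observer knows the graph. Even so, in the plane the presence of a biased coin cannot be decided with certainty. We show that the situation is reversed when every coin is slightly biased. The observer then needs no prior knowledge of the graph, and can recover it together with all the coins.

A random rooted graph $(G,o)$ is \emph{reversible} if the law of $(G,o,o')$, with $o'$ a uniformly chosen neighbor of $o$, is unchanged when $o$ and $o'$ are exchanged. Reversible laws are the degree-biased versions of unimodular laws with finite mean degree \cite{AL,BC}. The graph is \emph{ergodic} if events that do not depend on the root are trivial. We say that it has \emph{polynomial growth} if, for some $D$, the balls about the root satisfy
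\begin{equation}\label{eq:pg}
\Pp\big[\,|B(o,r)|>r^D\,\big]\le 1/r\qquad\text{for all integers }r\ge2 .
\end{equation}
This holds whenever $\E|B(o,r)|$ is bounded by a polynomial in $r$.

From now on the walk starts at $o$ and is \emph{lazy}: it stays put with probability $1/2$, and otherwise moves to a uniformly chosen neighbor. Given $G$, the biases are independent, with a common law $\nu$ on $[-1,1]$. If $\nu$ has no atoms the biases are distinct, and the countable set
\[
E(G,\theta)=\{(\theta_x,\theta_y): x\text{ and }y\text{ are neighbors}\}
\]
is a complete description of the graph and its coins.

\begin{thm}\label{thm:main}
There is a Borel map $\Psi$, from $\{-1,1\}^{\mathbb N}$ to sequences of points of $[-1,1]^2$, with the following property. For every recurrent ergodic reversible random graph of polynomial growth, and every $\nu$ without atoms, the set of terms of $\Psi(X)$ is almost surely equal to $E(G,\theta)$.
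\end{thm}

The map $\Psi$ depends neither on $\nu$ nor on the law of $G$, and $\nu$ may be uniform on $[-\epsilon,\epsilon]$ for any $\epsilon>0$. Ergodicity is only a convenience; see Section~\ref{sec:concl}. The theorem applies to $\Z^2$, to the infinite cluster of supercritical percolation on $\Z^2$, and to the uniform spanning tree of $\Z^2$. It also applies to the uniform infinite planar quadrangulation with parallel edges merged, which is recurrent \cite{GN} and has $\E|B(o,r)|=O(r^4)$ \cite{CD}. Its proof is completed in Section~\ref{sec:recon}.

The main step concerns an observer who knows the graph and the coins, but not where the walker is. It does not need recurrence, and is proved in Section~\ref{sec:locate}.

\begin{thm}\label{thm:locate}
Let $(G,o)$ be an ergodic reversible random graph of polynomial growth, and let $\nu$ have no atoms. There is a Borel rule which almost surely selects a vertex of $G$, using $X$ and the \emph{unrooted} graph with its biases.
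\end{thm}

Formally, there is a Borel set that almost surely contains $((G,\theta,x),X)$ for exactly one vertex $x$. To see what this gives, extend the walk to negative times and let $\widehat S_t$ be the vertex selected from $(X_{t-1},X_{t-2},\ldots)$. By stationarity, the law of the distance from $\widehat S_t$ to $S_t$ does not depend on $t$. So the walker can be followed forever with a tight error, however small the biases are, even on $\Z^d$ with $d$ large.

The next proposition, proved in Section~\ref{sec:fail}, shows what the hypotheses of Theorem~\ref{thm:main} are for.

\begin{prop}\label{prop:fail}
\mbox{}
\begin{description}
\item{(i)} If $G$ is transient and $\nu$ has no atoms, then no Borel function of $X$ equals one of the biases with positive probability.
\item{(ii)} The same conclusion holds for a certain recurrent ergodic reversible random graph, which does not have polynomial growth.
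\item{(iii)} If $\nu$ has an atom, there is a recurrent ergodic reversible random graph of linear growth whose isomorphism class cannot be recovered from $X$.
\item{(iv)} For the non-lazy walk, there is such a graph on which uniformly distributed biases cannot all be recovered.
\end{description}
\end{prop}

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
{\bf graph}&{\bf coins}&{\bf recoverable from $X$}\\
\hline
$\Z$, known&finitely many biased&the biases\\
$\Z^2$, known&one biased&not even its presence\\
polynomial growth, known&i.i.d., no atoms, known&the walker, up to a tight error\\
as above, recurrent, unknown&i.i.d., no atoms, unknown&the graph and all the biases\\
\hline
\end{tabular}
\end{center}

Theorem~\ref{thm:locate} is proved by finding rare stretches of tosses that serve as landmarks. A landmark of size $m$ occurs with probability at least $e^{-Cm}$, and it fits a wrong location with probability at most $e^{-Km}$. Under polynomial growth this suffices, provided $K/C$ is large. To make $K/C$ large, we wait until the biases near the walker happen to spell out a code for its position. This costs at most $\log2$ per vertex. While the walker stays in such a region it can be followed, and so the biases there can be measured to any precision. This gains an arbitrarily large amount of information per vertex.

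The closest earlier work is on scenery reconstruction, where the walker reports the color of its position on a known lattice; see \cite{BK} and the survey \cite{HS}. Matzinger \cite{Ma} reconstructed two-color sceneries on $\Z$. Matzinger and Rolles \cite{MR} allowed a small probability of error in the observations, and L\"owe and Matzinger \cite{LM} treated $\Z^2$ with a very large number of colors. For unknown graphs, Benjamini, Kozma, Lov\'asz, Romik and Tardos \cite{BKLRT} studied what the return times to one vertex reveal about a finite graph. The recent preprint \cite{Gr} determines how many colors are needed to recover an unknown graph from the color record of a walk. We know of no earlier theorem that recovers an unknown infinite graph from noisy binary observations.

Several ingredients have precedents. Rare stretches with a large likelihood ratio are the long runs of \cite{LPP}, and they drive the work of Junk and Lacoin \cite{JL} on directed polymers. Linear combinations of products of tosses are used to extract biases in \cite{LP}. Our random partitions are a variant of those of Miller, Peng and Xu \cite{MPX}. Passing from agreement of predictions to agreement of filters is the observability method of van Handel \cite{vH}, and entropy is used for a similar purpose in \cite{RvH}.

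Section~\ref{sec:defs} fixes notation, and Section~\ref{sec:moments} shows how to estimate functions of a bias. Section~\ref{sec:code} constructs the position code, and Section~\ref{sec:learn} uses it to measure biases in finite sets. The two theorems follow in Sections~\ref{sec:locate} and~\ref{sec:recon}. Counterexamples and open questions occupy the last two sections.

\section{Definitions.}\label{sec:defs}

Graphs are infinite, connected, locally finite and simple, with distance $d$, and $\vol A=\sum_{x\in A}\deg x$. The lazy walk has transition operator $P$ and transition probabilities $p_t(x,y)$. Until the end of Section~\ref{sec:recon}, $(G,o)$ is an ergodic reversible random graph of polynomial growth and $\nu$ has no atoms. Constants may depend on $\nu$ and on the law of $G$. Numbered constants keep their values, while $C$ may change from line to line.

Give every vertex an infinite sequence of independent uniform \emph{labels}. The first label of $x$ generates $\theta_x$, and the others are \emph{auxiliary}. Each new construction uses labels not used before, and ties are broken by labels. A \emph{field} is a Borel, isomorphism-invariant function of the labelled graph and a vertex. When taking norms we identify a field $f$ with the random variable $f(o)$. An object is called auxiliary if it is built in this invariant way from $G$ and the auxiliary labels alone. Let $\A$ be the $\sigma$-field generated by $(G,o)$ and the auxiliary labels.

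Two independent lazy walks from $o$ define $\{S_t\}_{t\in\Z}$, and a coin is tossed at every integer time. We use two standard consequences of reversibility \cite{AL,BC}. First, the joint law of the labelled graph, the path and the tosses is invariant under shifts and reversal of time. In particular, $P$ is self-adjoint on square-integrable fields, and $0\le P\le I$. Second, every nonnegative invariant function $f$ of the labelled graph and two vertices satisfies the mass transport principle
\begin{equation}\label{eq:mtp}
\E\Big[\frac1{\deg o}\sum_x f(o,x)\Big]=\E\Big[\frac1{\deg o}\sum_x f(x,o)\Big].
\end{equation}
Suppose an invariant partition into finite cells is given, and $A(x)$ is the cell of $x$. For a field $u\ge0$, take $f(x,y)=\one_{\{y\in A(x)\}}u(y)\deg x/\vol A(x)$ to get
\begin{equation}\label{eq:cell}
\E\Big[\frac1{\vol A(o)}\sum_{x\in A(o)}u(x)\Big]=\E\Big[\frac{u(o)}{\deg o}\Big].
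\end{equation}

Since $\vol B(o,r)\le|B(o,r+1)|^2$, we may increase $D$ so that (\ref{eq:pg}) holds with $\vol B(o,r)$ in place of $|B(o,r)|$. Then $\Pp[\vol B(o,r)>R^D]\le1/R$ for all integers $R\ge r\ge2$. Summing these tails, and applying Borel--Cantelli along powers of $2$, gives
\begin{equation}\label{eq:growth}
\E\log\vol B(o,r)\le C\log r\quad(r\ge2),\qquad \vol B(o,r)\le r^{2D}\ \text{ for all large $r$, a.s.}
\end{equation}
We also use the universal heat kernel bound for the lazy walk on an infinite connected graph (see \cite{Ly}):
\begin{equation}\label{eq:hk}
p_t(x,y)\le C\deg(y)/\sqrt{t+1}.
\end{equation}

\begin{lem}\label{lem:escape}
Let $\kappa=1/(2D+2)$. Then $\Pp[d(S_0,S_t)\le t^\kappa]\le Ct^{-\kappa}$ for $t\ge1$.
\end{lem}

\begin{proof}
With $r=\lceil t^\kappa\rceil+1$, the probability is at most $1/r+Cr^Dt^{-1/2}$, by (\ref{eq:pg}) and (\ref{eq:hk}).
\end{proof}

\begin{lem}\label{lem:centers}
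For every integer $T\ge2$ there is an auxiliary map $z_T$ from vertices to vertices such that $d(x,z_T(x))\le T^4$ for all $x$, and
\[
\Pp[z_T\text{ is not constant on }B(o,T)]\le C/T .
\]
\end{lem}

\begin{proof}
Take independent standard exponential variables $W_z$. Let $z_T(x)$ be the vertex $z\in B(x,T^4)$ that minimizes $W_ze^{d(x,z)/T^2}$.

Given $(G,o)$, the scores $W_ze^{d(o,z)/T^2}$, $z\in B(o,2T^4)$, are independent exponential variables with rates $\lambda_z=e^{-d(o,z)/T^2}$. Their total rate $\Lambda$ is at least $1$. The score of $z$ is smaller than all the others by a factor $e^{2/T}$ with probability at least $e^{-2/T}\lambda_z/\Lambda$, and these events are disjoint. Moving the base point within $B(o,T)$ changes each score by a factor at most $e^{1/T}$. So if some $z\in B(o,T^4/2)$ wins by this margin, then $z_T\equiv z$ on $B(o,T)$. The conditional probability of this is at least
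\[
e^{-2/T}\big(1-|B(o,2T^4)|\,e^{-T^2/2}\big).
\]
Now apply (\ref{eq:pg}).
\end{proof}

\section{Estimating Functions of a Bias.}\label{sec:moments}

If the walker could be held still, a product of $j$ tosses would estimate $\theta_x^j$. We imitate this by approximately inverting $P$.

\begin{lem}\label{lem:mix}
If $g$ is a square-integrable field with $\E[g\mid G,o]=0$, then $P^Lg\to0$ and $(I-P)^Lg\to0$ in $L^2$ as $L\to\infty$.
\end{lem}

\begin{proof}
Both operators are contractions, so we may assume that $g$ is bounded and uses only labels within some distance $r$. Given $G$, the variables $g(x)$ and $g(y)$ are then centered, and independent if $d(x,y)>2r$. The entries of $I-P$ have the same absolute values as those of $P$. Hence both squared norms are at most $\|g\|_\infty^2\,\Pp[d(S_{-L},S_L)\le2r]$, which tends to $0$ by Lemma~\ref{lem:escape}.
\end{proof}

In particular, a square-integrable field with $Pg=g$ does not depend on the labels, and so is constant by ergodicity of $G$. Therefore the stationary process formed by the labelled graph seen from $S_t$, together with $X_t$, is ergodic.

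A \emph{statistic} is a function $F$ of finitely many of $X_0,X_1,\ldots$. Its \emph{mean field} $f(x)$ is the expectation of $F$, given the labelled graph, for the walk started at $x$.

\begin{lem}\label{lem:moments}
\mbox{}
\begin{description}
\item{(i)} Let the biases be any field, possibly with dependent values, such that $\theta_o$ has law $\nu$ given $(G,o)$. For every continuous $\psi$, the field $\psi(\theta)$ is an $L^2$ limit of mean fields of statistics.
\item{(ii)} For $n,i,j\ge0$ there is a sequence of statistics $F_L$, depending only on $n,i,j$, whose mean fields converge in $L^2$ to $P^n(\theta^iP\theta^j)$ whenever the biases are i.i.d.
\end{description}
\end{lem}

\begin{proof}
The contraction $\Pi_L=I-(I-P)^L$ is a polynomial $\sum_{s=1}^L\gamma_sP^s$ with no constant term. If $F$ has mean field $f$, then $F(X_1,X_2,\ldots)$ has mean field $Pf$, and
\[
X_0\sum_{s=1}^L\gamma_sF(X_s,X_{s+1},\ldots)\quad\text{has mean field}\quad\theta\,\Pi_Lf .
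\]
Starting from $F=1$, we get statistics with mean fields $(\theta\Pi_L)^j1$ and $P^n(\theta\Pi_L)^iP(\theta\Pi_L)^j1$.

If $f_L\to g$ in $L^2$ and $\E[g\mid G,o]$ is constant, then $\theta\Pi_Lf_L\to\theta g$, by Lemma~\ref{lem:mix} and $(I-P)1=0$. Taking $g=1,\theta,\theta^2,\ldots$ in turn shows that $(\theta\Pi_L)^j1\to\theta^j$. The Weierstrass theorem now gives (i).

For i.i.d.\ biases with moments $m_j=\int u^j\,d\nu$, we have $\E[\theta^lP\theta^j\mid G,o]=(m_{l+j}+m_lm_j)/2$, which is constant. So the induction continues through $g=\theta^lP\theta^j$ for $l<i$, and gives (ii).
\end{proof}

\section{Biases That Encode the Position.}\label{sec:code}

Let $\sg(u)$ be $+1$ or $-1$ according as $u$ lies above or below a fixed median of $\nu$. Put
\[
\alpha=\int u\,d\nu,\qquad \beta=\int u\sg(u)\,d\nu>0 .
\]
Given an auxiliary field $\Phi$ with values in $[-1,1]$, let $\Q$ be the law under which, given $\A$, the biases are independent and $\theta_x$ has distribution
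\begin{equation}\label{eq:tilt}
\big(1+\Phi(x)\sg(u)\big)\,\nu(du).
\end{equation}
This distribution has mean $\alpha+\beta\Phi(x)$, and its density with respect to $\nu$ is at most $2$. We generate $\theta_x$ from $\Phi(x)$ and the first label of $x$. The biases are then still a field, so stationarity and (\ref{eq:mtp}) hold under $\Q$.

\begin{prop}\label{prop:code}
There are an auxiliary field $\Phi$ as above, with $\E[\Phi\mid G,o]=0$, and a constant $c_0>0$, with the following property. For every $t\ge0$ there is a guess $Y_t\in B(S_0,t)$, computed from $G$, the auxiliary labels, $S_0$ and $X_0,\ldots,X_{t-1}$, such that $\Q[Y_t=S_t]\ge c_0$.
\end{prop}

The code has infinitely many levels. At each level a large region is named by $J$ real numbers, and each small region inside it displays one of them.

\begin{proof}
Fix an integer $q\ge10/\kappa$, and let $T_1=2$ and $T_{i+1}=T_i^q$. If $n=T_{i+1}$, then $n^{\kappa/2}\ge2T_i^4$. Applying Lemma~\ref{lem:escape} to the pairs with $|s-s'|\ge\sqrt n$ gives
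\begin{equation}\label{eq:pairs}
\sum_{s,s'=1}^{n}\Pp[d(S_s,S_{s'})\le2T_i^4]\le Cn^{2-\kappa/2}\qquad(n=T_{i+1}).
\end{equation}
For $j\ge1$ put $a_j=T_{2j}$, $b_j=T_{2j+1}$, $R_j=3b_j^4$ and $\epsilon_j=a_j^{-\kappa/8}$. Since $R_{j+1}=3a_j^{4q^3}$ and $2^j=a_j^{o(1)}$, we can fix an integer $J$ so large that
\begin{equation}\label{eq:J}
R_{j+1}^D\,(2^{j+2}J\epsilon_j)^J\le C/a_j\qquad\text{for all }j.
\end{equation}

For each $j$ and each vertex $z$, take independent variables $w_j(z,1),\ldots,w_j(z,J)$, uniform on $[-1,1]$, and $\iota_j(z)$, uniform on $\{1,\ldots,J\}$. With the maps of Lemma~\ref{lem:centers}, define
\[
\Phi_j(x)=\sum_{i\ge j}2^{-i}\,w_i\big(z_{b_i}(x),\iota_i(z_{a_i}(x))\big),\qquad\Phi=\Phi_1 .
\]
Then $|\Phi|\le1$ and $\E[\Phi\mid G,o]=0$.

We next define test $j$, which compares a vertex with a sequence of tosses $X_1,X_2,\ldots$. Write $a=a_j$ and $b=b_j$, and set
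\[
M_s=\frac1a\sum_{t=s}^{s+a-1}\frac{X_t-\alpha}{\beta},\qquad1\le s\le b-a .
\]
Call a real number $u$ \emph{frequent} if $|M_s-u|\le\epsilon_j$ for at least $b/(4J)$ values of $s$. The frequent numbers form a set of Lebesgue measure at most $8J\epsilon_j$. A vertex $x$ \emph{passes test $j$} if all $J$ of the numbers
\begin{equation}\label{eq:name}
2^{-j}w_j(z_b(x),h)+\Phi_{j+1}(x),\qquad1\le h\le J,
\end{equation}
are frequent.

\smallskip
\emph{Distant vertices fail.} If $d(o,x)>R_j$, then $z_b(x)\ne z_b(S_t)$ for all $1\le t\le b$. Given $G$, the path and the maps $z_T$, the vector $w_j(z_b(x),\cdot)$ is thus independent of $(X_1,\ldots,X_b,\Phi_{j+1}(x))$. So $x$ passes with conditional probability at most $(2^{j+2}J\epsilon_j)^J$. By (\ref{eq:pg}) and (\ref{eq:J}),
\begin{equation}\label{eq:false}
\Q[\text{some $x$ with }R_j<d(o,x)\le R_{j+1}\text{ passes test }j]\le C/a_j .
\end{equation}

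\smallskip
\emph{The root passes.} Let $\xi_t=(X_t-\alpha)/\beta-\Phi_j(S_t)$. Condition on $G$, the path, all the maps $z_T$ and $\iota_i$, and the $w_i$ with $i\ge j$. The $\xi_t$ are then bounded and centered, and $\xi_t,\xi_{t'}$ are independent if $d(S_t,S_{t'})>2T_{2j-1}^4$. By (\ref{eq:pairs}), an average of $a$ consecutive $\xi_t$ has second moment at most $Ca^{-\kappa/2}$. By Lemma~\ref{lem:centers} and stationarity, $\Phi_j$ is constant on $B(S_s,a)$ except with probability $C\sum_{i\ge2j}1/T_i\le C/a$. Chebyshev's inequality therefore gives
\[
\Q\big[\,|M_s-\Phi_j(S_s)|>\epsilon_j\,\big]\le Ca^{-\kappa/4}.
\]
By Markov's inequality, except with probability $Ca^{-\kappa/4}$, this event occurs for at most $b/(4J)$ values of $s$.

For $1\le h\le J$, let $N_h$ count the $s\le b-a$ with $\iota_j(z_a(S_s))=h$. Given $G$, the path and $z_a$, its mean is $(b-a)/J\ge3b/(4J)$. Two of its terms are independent if $d(S_s,S_{s'})>2a^4$, so its variance is at most $Cb^{2-\kappa/2}$ by (\ref{eq:pairs}). Thus all the $N_h$ are at least $b/(2J)$, except with probability $Cb^{-\kappa/2}$.

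Finally, except with probability $C/b$, the maps $z_{T_i}$ with $i\ge2j+1$ are all constant on $B(o,b)$. In that case, for each $s$ counted by $N_h$, the value $\Phi_j(S_s)$ is the $h$th number in (\ref{eq:name}) for $x=o$. Combining the three estimates,
\begin{equation}\label{eq:true}
\Q[o\text{ fails test }j]\le Ca_j^{-\kappa/4}.
\end{equation}

\smallskip
\emph{The guess.} Choose $j_0$, and then $V$, so that with probability at least $1/2$ we have $|B(o,R_{j_0})|\le V$ and none of the events in (\ref{eq:false}) and (\ref{eq:true}) occurs for any $j\ge j_0$. At time $t$, list the vertices of $B(S_0,t)$ that pass, for the sequence $X_{t-1},\ldots,X_0$, every test $j\ge j_0$ with $b_j\le t$. Each listed vertex is within distance $2t$ of $S_t$, and $R_j<2t$ implies $b_j\le t$. By stationarity and time reversal, with probability at least $1/2$ the list contains $S_t$ and has at most $V$ members. Let $Y_t$ be the member with the smallest fresh label, or $S_0$ if the list is empty. The proposition holds with $c_0=1/(2V)$.
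\end{proof}

\section{Measuring the Coins in a Finite Set.}\label{sec:learn}

Consider the following experiment under $\Q$. Fix integers $k$ and $l$, and put $\lambda=k^{-1/4}$ and $k'=k+l$. From each vertex $x$ start a Poisson number of \emph{runs}, with mean $\lambda\deg x$. These numbers are drawn from fresh auxiliary labels. Each run is an independent lazy walk of $k'$ steps, with its tosses. The observer sees $G$, the auxiliary labels, and the starting point and tosses of every run.

\begin{lem}\label{lem:exp}
There is $c_1>0$ such that for every $\delta>0$ one can choose $l$ so that the following holds for all large $k$. The observer can assign to each vertex $y$ a set $I_y$ with $\nu(I_y)\le\delta$, using only the runs started in $B(y,k)$, in such a way that $\Q[\theta_o\in I_o]\ge c_1$.
\end{lem}

The point is that $c_1$ does not depend on $\delta$.

\begin{proof}
Each run has its own guesses $Y_t$ from Proposition~\ref{prop:code}. For a quantity $\Xi_t$ attached to a run at time $t$, write
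\[
\langle\Xi\rangle_y=\frac1{\lambda k\deg y}\sum_{\rm runs}\ \sum_{t=0}^{k-1}\one_{\{Y_t=y\}}\,\Xi_t .
\]
Transporting mass from the start of a run to $Y_t$, we get from (\ref{eq:mtp}) that, for $\Xi\ge0$,
\begin{equation}\label{eq:palm}
\E_\Q\langle\Xi\rangle_o=\frac1k\sum_{t<k}\E_\Q\,\Xi_t ,
\end{equation}
where the right side refers to a single walk from $o$.

Let $U=\langle\one_{\{Y_t=S_t\}}\rangle_o$, so that $\E_\Q U\ge c_0$. Put $n=\lambda k\deg o$. Then $nU$ is at most the total number of visits to $o$ by all runs at times $t<k$. Given $G$, this number has mean $n$. Since the runs form a Poisson process, its variance is at most $2n\sum_{t<k}p_t(o,o)$, and by (\ref{eq:hk}) this is at most $Cn^2k^{-1/4}$. So $\E_\Q U^2\le2$ for large $k$, and the Paley--Zygmund inequality gives
\begin{equation}\label{eq:U}
\Q[U\ge c_0/2]\ge c_0^2/8 .
\end{equation}

Let $N_0=384/c_0^3$. Take finitely many tent functions $\psi_i\ge0$ on $[-1,1]$, with $\sum_i\psi_i=1$ and $\max_i\psi_i\ge1/2$ everywhere, whose supports have $\nu$-measure at most $\delta/N_0$. This is possible because $\nu$ has no atoms. Under $\Q$ the bias $\theta_o$ has law $\nu$ given $(G,o)$. So by Lemma~\ref{lem:moments}(i), for any $\eta>0$ there are statistics $F_i$, all depending on $X_0,\ldots,X_l$ for some $l$, whose mean fields satisfy $\|f_i-\psi_i(\theta)\|_1\le\eta$. Put
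\[
Z_i(y)=\langle F_i(X_t,\ldots,X_{t+l})\rangle_y,\qquad A_i=\langle\psi_i(\theta_{S_t})\rangle_o .
\]

By (\ref{eq:palm}) and stationarity, $\E_\Q|\langle f_i(S_t)\rangle_o-A_i|\le\eta$. The difference $Z_i(o)-\langle f_i(S_t)\rangle_o$ is $1/n$ times the sum of the terms
\[
\one_{\{Y_t=o\}}\big(F_i(X_t,\ldots,X_{t+l})-f_i(S_t)\big).
\]
Each term is centered given the labelled graph, the path of its run up to time $t$ and the tosses before $t$. So two terms are orthogonal if they come from different runs, or from times more than $l$ apart. Since $\E_\Q\langle1\rangle_o=1$, the difference has second moment at most $4(2l+1)\|F_i\|_\infty^2/(\lambda k)$. Choosing $\eta$ small and then $k$ large, we get
\[
\Q\big[\max_i|Z_i(o)-A_i|>c_0/12\big]\le c_0^2/32 .
\]
Also $\sum_iA_i=\langle1\rangle_o$ has mean $1$, so it exceeds $32/c_0^2$ with probability at most $c_0^2/32$.

Let $I_y$ be the union of the supports of those $\psi_i$ for which $Z_i(y)\ge c_0/6$, provided there are at most $N_0$ of them. Otherwise let $I_y$ be empty. Suppose that $U\ge c_0/2$ and that neither of the last two exceptional events occurs. Every index selected at $o$ then has $A_i\ge c_0/12$, so at most $N_0$ indices are selected. An index with $\psi_i(\theta_o)\ge1/2$ has $A_i\ge U/2\ge c_0/4$, so it is selected. Hence $\theta_o\in I_o$. By (\ref{eq:U}) we may take $c_1=c_0^2/16$.
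\end{proof}

We now return to i.i.d.\ biases and a single walker, and pay for the experiment as a rare event.

\begin{prop}\label{prop:cells}
There are constants $c_3,C_3>0$ such that for every $K$ there exist an integer $L$ and an auxiliary family of disjoint connected sets, called \emph{good cells}, which covers $o$ with probability at least $c_3$ and has the following properties. Each good cell $A$ has volume at most $L$. It has an auxiliary base vertex $v_A$, duration $n_A\le L$ and test $\T_A$. The test accepts or rejects a word in $\{-1,1\}^{n_A}$, using only the biases in $A$. Under $\Pp$, given $\A$:
\begin{description}
\item{(i)} every fixed word is accepted with probability at most $e^{-K\vol A}$;
\item{(ii)} with probability at least $e^{-C_3\vol A}$, the walk started at $v_A$ stays in $A$ up to time $n_A$, is at $v_A$ at that time, and has its tosses $X_0,\ldots,X_{n_A-1}$ accepted.
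\end{description}
\end{prop}

\begin{proof}
Choose $\Delta$ with $\Pp[\deg o>\Delta]\le c_1/4$, and put $c_2=c_1/(8\Delta)$. Given $K$, choose $\delta\in(0,1)$ with $2\delta^{c_2}\le e^{-K}$, and apply Lemma~\ref{lem:exp}.

Let the \emph{cells} be the connected components of the level sets of a fresh map $z_T$. They are finite. Discard the runs started at $x$ unless $B(x,k')\subset A(x)$, and compute the sets $I_y$ from the remaining runs. Then $I_y$ uses only runs that stay in $A(y)$. If $T\ge2k'$ and $z_T$ is constant on $B(o,T)$, then $I_o$ is unchanged. So for large $T$ we still have $\Q[\theta_o\in I_o]\ge c_1/2$.

For a cell $A$ define
\begin{align*}
{\rm gain}(A)&=\#\{y\in A:\theta_y\in I_y\},\\
{\rm cost}(A)&=\sum_{x\in A}\Big(\log2+\deg(x)\log(2\deg x)+\sum_{\text{runs from }x}\log\frac1{p_{k'}(S_{k'},x)}\Big).
\end{align*}
By (\ref{eq:cell}), the ratio ${\rm gain}(A(o))/\vol A(o)$ has $\Q$-mean at least $2c_2$. It is at most $1$, so it is at least $c_2$ with probability at least $c_2$. By time reversal and (\ref{eq:growth}),
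\[
\E\log\frac1{p_{k'}(S_{k'},o)}=\E\log\frac1{p_{k'}(o,S_{k'})}\le\E\log|B(o,k')|\le C\log k' .
\]
So (\ref{eq:cell}) bounds the mean of ${\rm cost}(A(o))/\vol A(o)$ by $\log2+\E\log(2\deg o)+C\lambda\log k'$. We take $k$ so large that the last term is at most $1$. The mean is then bounded by a constant $C_1$ that does not depend on $K$. With $C_2=2C_1/c_2$, the event
\[
\mathcal E_A=\{{\rm gain}(A)\ge c_2\vol A,\ \ {\rm cost}(A)\le C_2\vol A\}
\]
satisfies $\Q[\mathcal E_{A(o)}]\ge c_2/2$. Therefore $\Q[\mathcal E_{A(o)}\mid\A]\ge c_2/4$ with probability at least $c_2/4$.

Next we give each cell a schedule. Choose $v_A\in A$ and a closed tour from $v_A$ that crosses each edge of a spanning tree of $A$ once in each direction. At the first visit of the tour to $x$, insert one \emph{slot} of $2k'$ steps for every retained run from $x$. Let $n_A$ be the total duration. A walk \emph{keeps the schedule} if it makes the moves of the tour at the prescribed times, and ends each slot where it began it. Such a walk stays in $A$.

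The test $\T_A$ reads the first half of each slot as the tosses of a run, and computes the sets $I_y$. It accepts if at least $c_2\vol A$ vertices $y\in A$ have $\theta_y\in I_y$. Call $A$ good if $\Q[\mathcal E_A\mid\A]\ge c_2/4$ and both $\vol A$ and $n_A$ are at most $L$. For large $L$, the root is in a good cell with probability at least $c_3=c_2/8$.

For a fixed word the sets $I_y$ are $\A$-measurable. So the word is accepted with probability at most $2^{|A|}\delta^{c_2\vol A}\le e^{-K\vol A}$, which is (i).

For (ii), consider the joint law under $\Pp$ of the biases in $A$ and the first halves of the slots, restricted to the event that the schedule is kept. It is at least $e^{-{\rm cost}(A)}$ times the joint law under $\Q$ of the biases in $A$ and the runs. Indeed, by (\ref{eq:tilt}) each bias contributes a factor of at least $1/2$. The tour leaves $x$ at most $\deg x$ times, and each such move has probability $1/(2\deg x)$. The second half of a slot returns to $x$ with probability $p_{k'}(S_{k'},x)$. The probability in (ii) is therefore at least $(c_2/4)e^{-C_2\vol A}$, and we take $C_3=C_2+\log(4/c_2)$.
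\end{proof}

\section{Locating the Walker.}\label{sec:locate}

We first string good cells together to get landmarks of every size.

\begin{lem}\label{lem:landmark}
There is a constant $C_4$ such that for every $K$ there exist integers $m_0,M$ and an auxiliary set of \emph{rich} vertices, with $\Pp[o\text{ is rich}]>0$, for which the following holds. If $x$ is rich, then $\vol B(x,r)\le r^{2D}$ for all $r\ge m_0$. Moreover, for each $m\ge m_0$ there is an auxiliary test $\T_{x,m}$ of words of length $Mm$, using only the biases in $B(x,Mm)$, such that, given $\A$:
\begin{description}
\item{(i)} every fixed word is accepted with probability at most $e^{-Km}$;
\item{(ii)} the tosses of the walk started at $x$ are accepted with probability at least $e^{-C_4m}$.
\end{description}
\end{lem}

\begin{proof}
Take the good cells for $K$. Give each edge the sum of fresh labels at its ends as a weight, and delete every edge that is the heaviest in some cycle. What remains is a forest. The lightest edge leaving any finite set survives, so all its trees are infinite.

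Order the forest neighbors of each vertex cyclically. For a directed forest edge $(x,y)$, let $\sigma(x,y)=(y,z)$, where $z$ follows $x$ in the order at $y$. This is a bijection of the directed forest edges, and its orbits trace the contours of the trees. A periodic orbit would cover a whole tree, so no orbit repeats a directed edge. By (\ref{eq:mtp}), $\sigma$ preserves the finite measure $\mathbf M$ on edge-rooted labelled graphs given by
\[
\int\varphi\,d\mathbf M=\E\Big[\frac1{\deg o}\sum_{y:\ (o,y)\text{ in the forest}}\varphi(o,y)\Big].
\]

For each good cell $A$ choose a forest edge $e_A$ directed out of $v_A$. Put $g(e_A)=\vol A$, and $g=0$ on the other edges. Put $h(x,y)=\log(2\deg x)$. Then $\int g\,d\mathbf M\ge c_3$ by (\ref{eq:cell}), and $\int h\,d\mathbf M\le h_0:=\E\log(2\deg o)$. Let $\bar g$ and $\bar h$ be the limits of the ergodic averages along $\sigma$. They have the same integrals as $g$ and $h$. So on a set of positive $\mathbf M$-measure,
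\[
\infty>\bar g\ge(c_3/h_0)\,\bar h>0 .
\]

For an edge $e$ in this set, let $e=e_0,e_1,\ldots,e_N$ be the shortest initial piece of its orbit with $\sum_i g(e_i)\ge m$. For all large $m$,
\begin{equation}\label{eq:tour}
m\le\sum_{i=0}^Ng(e_i)\le2m,\qquad\sum_{i=0}^Nh(e_i)\le2h_0m/c_3 .
\end{equation}
Call $x$ rich if the stated volume bound holds at $x$, and some edge out of $x$ satisfies (\ref{eq:tour}) for all $m\ge m_0$. For large $m_0$ the root is rich with positive probability.

Fix such an edge for each rich $x$, and consider this itinerary: cross $e_0,\ldots,e_N$ in order, but before crossing an edge of the form $e_A$, spend $n_A$ steps in $A$. Since $h\ge\log2$, we have $N+1\le3h_0m/c_3$. So there is an $M$ such that the itinerary lasts at most $Mm$ steps and its cells lie in $B(x,Mm)$. Let $\T_{x,m}$ accept a word if each $\T_A$ accepts the part of the word allotted to $A$.

The cells involved are distinct, so their biases are independent. Proposition~\ref{prop:cells} and (\ref{eq:tour}) give (i). They also give (ii), with $C_4=2h_0/c_3+2C_3$.
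\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:locate}]
Apply Lemma~\ref{lem:landmark} with $K=9C_4(4D+1)+1$, and put $n_m=\lceil e^{9C_4m}\rceil$. For $m\ge m_0$, say that a rich vertex $x$ is \emph{$m$-sighted} if $\T_{x,m}$ accepts $(X_t,\ldots,X_{t+Mm-1})$ for some $1\le t\le n_m$. This notion does not refer to the root. We claim that almost surely, for all large $m$:
\begin{description}
\item{(a)} no $x$ with $3n_m<d(o,x)\le n_m^2$ is $m$-sighted;
\item{(b)} some $x\in B(o,n_m)$ is $m$-sighted.
\end{description}
Write $n=n_m$ and condition on $\A$.

For $x$ as in (a), the tosses in question are made in $B(o,n+Mm)$. For large $m$ this ball is disjoint from $B(x,Mm)$, so the tosses are independent of the biases used by the test. By (\ref{eq:growth}) and Lemma~\ref{lem:landmark}(i), claim (a) fails with conditional probability at most $n^{4D+1}e^{-Km}\le Ce^{-m}$ for large $m$. This is summable.

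For (b), let $\tau_1$ be the first positive time at which the walk is at a rich vertex. Let $\tau_{i+1}$ be the first time after $\tau_i+Mm$ at which it is at a rich vertex more than $2Mm$ away from each of $S_{\tau_1},\ldots,S_{\tau_i}$. Trial $i$ \emph{succeeds} if $\T_{S_{\tau_i},m}$ accepts the tosses starting at time $\tau_i$.

The path is independent of the biases, and trial $i$ involves only the biases in $B(S_{\tau_i},Mm)$. These balls are disjoint. Hence, given the path up to $\tau_i<\infty$ and the outcomes of the earlier trials, trial $i$ succeeds with probability at least $e^{-C_4m}$. Let $N=\lceil e^{2C_4m}\rceil\le2n^{2/9}$. The probability that $N$ trials take place and all fail is at most $\exp(-e^{C_4m})$, which is summable. It remains to show that $\tau_N\le n$ for all large $m$.

Let $\ell_n(x)$ be the number of visits to $x$ up to time $n$. By (\ref{eq:hk}), its mean is at most $C\sqrt n\deg x$ from any starting point. Markov's inequality and the strong Markov property then show that $\ell_n(x)>3jC\sqrt n\deg x$ has probability at most $2^{-j}$ for every integer $j\ge1$. A union bound over $B(o,n)$ shows that almost surely $\ell_n(x)\le n^{2/3}\deg x$ for all $x$ and all large $n$.

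If $\tau_N>n$, then every rich vertex visited at times $1,\ldots,n$ lies within distance $2Mm$ of one of fewer than $N$ trial centers. The number of times at which the walk is at a rich vertex is then at most
\[
2n^{2/9}\,(2Mm)^{2D}\,n^{2/3}=o(n).
\]
By the ergodic theorem that number is asymptotic to $n\,\Pp[o\text{ is rich}]$. This proves (b).

Let $\Lambda_j$ be the set of vertices $z$ such that, for every $m\ge j$, some vertex of $B(z,n_m)$ is $m$-sighted. By (b), $o\in\Lambda_j$ for all large $j$. Each $\Lambda_j$ is finite. Indeed, $5n_{m+1}\le n_m^2$ for large $m$, so (a) excludes every $z$ with $4n_m<d(o,z)\le4n_{m+1}$. Let $\Lambda$ be the first nonempty $\Lambda_j$ with $j\ge m_0$. It is a finite set defined without the root.

To remove the auxiliary labels, average the uniform distribution on $\Lambda$ over them. This gives a probability measure on the vertices that depends only on the unrooted graph, the biases and $X$. Among its atoms of largest mass, select the one with the largest bias.
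\end{proof}

\section{Reconstruction in the Recurrent Case.}\label{sec:recon}

In this section $G$ is almost surely recurrent. Let $\omega_t$ be the isomorphism class of $(G,\theta,S_t)$, and write $X_0^{N-1}=(X_0,\ldots,X_{N-1})$. With $H$ denoting entropy, put
\[
H_N=H(X_0^{N-1}),\qquad H'_N=H(X_0^{N-1}\mid\omega_0).
\]
The difference $H_N-H'_N$ is the mutual information between $\omega_0$ and $X_0^{N-1}$, and is nondecreasing in $N$.

\begin{lem}\label{lem:entropy}
$H_N-H'_N=o(N)$.
\end{lem}

\begin{proof}
Fix $k\ge2$ and cut time into blocks of length $k$. Conditioning the $j$th block also on $\omega_{jk}$, and using the Markov property, gives $H'_{nk}\ge nH'_k$. Choose a function $\chi$, with values in a finite set $\Sigma$, such that $H(X_0^{k-1}\mid\chi(\omega_0))\le H'_k+1$. With $\chi_j=\chi(\omega_{jk})$, we have $H_{nk}\le H(\chi_0,\ldots,\chi_{n-1})+n(H'_k+1)$. Hence
\begin{equation}\label{eq:blocks}
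H_{nk}-H'_{nk}\le n+H(\chi_0,\ldots,\chi_{n-1}).
\end{equation}

To bound the last entropy we number the vertices. For $i\ge1$, put $x$ and $y$ in the same class of level $i$ if $z_{2^l}(x)=z_{2^l}(y)$ for all $l\ge i$. Let the classes of level $0$ be single vertices. These partitions are nested, and a class of level $i$ has diameter at most $2^{4i+1}$. By Lemma~\ref{lem:centers} and Borel--Cantelli, any two vertices eventually share a class. Order the subclasses of each class by their smallest labels. This gives an auxiliary linear order on the vertices in which every class is an interval.

Let $\Delta_j$ be the signed number of places from $S_{jk}$ to $S_{(j+1)k}$ in this order. If $2^i\ge k$, then $S_0$ and $S_k$ share a class of level $i$ except with probability $C2^{-i}$. By (\ref{eq:pg}),
\[
\Pp\big[\,|\Delta_0|>2^{(4i+1)D}\,\big]\le C2^{-i}\qquad(2^i\ge k).
\]
Thus $\E\log(1+|\Delta_0|)\le C\log k$. An integer random variable $\Delta$ has entropy at most $C+2\E\log(1+|\Delta|)$, so $H(\Delta_j)\le C\log k$.

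The $\Delta_j$ determine which of the vertices $S_{jk}$ coincide, and $\chi_j$ is the same at coinciding vertices. Therefore
\[
H(\chi_0,\ldots,\chi_{n-1})\le Cn\log k+\log|\Sigma|\cdot\E\,\#\{S_0,\ldots,S_{nk}\}.
\]
By time reversal, the expected range equals $\sum_{t\le nk}\Pp[S_1,\ldots,S_t\ne S_0]$. For fixed $k$ this is $o(n)$, by recurrence. Now (\ref{eq:blocks}) gives $\limsup_N(H_N-H'_N)/N\le(1+C\log k)/k$, and $k$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By time reversal, it suffices to recover $E(G,\theta)$ from the past $X^-=(X_{-1},X_{-2},\ldots)$. Let $\F=\sigma(X^-)$. Let $\hat o$ be the vertex that the rule of Theorem~\ref{thm:locate} selects from $X^-$. Let $\widehat\F$ be generated by $X^-$ and the isomorphism class of $(G,\theta,\hat o)$. Because the rule does not use the root,
\begin{equation}\label{eq:tail}
\F\subset\widehat\F\subset\sigma(X^-,\omega_{-n})\qquad\text{for every }n\ge0 .
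\end{equation}

Fix $m\ge1$. By (\ref{eq:tail}), stationarity and the Markov property,
\[
H'_{n+m}-H'_n=H(X_0^{m-1}\mid X^-,\omega_{-n})\le H(X_0^{m-1}\mid\widehat\F)\le H(X_0^{m-1}\mid\F)\le H_{n+m}-H_n .
\]
By Lemma~\ref{lem:entropy}, the difference between the outer terms has Ces\`aro averages in $n$ that tend to $0$. So the two conditional entropies given $\widehat\F$ and $\F$ are equal. It follows that
\begin{equation}\label{eq:pred}
\E[F\mid\widehat\F]=\E[F\mid\F]\qquad\text{for every statistic }F .
\end{equation}

Let $\rho_n$ be the conditional law of $(\theta_{S_n},\theta_{S_{n+1}})$ given $\widehat\F$. Fix $n,i,j\ge0$, and take the statistics $F_L$ of Lemma~\ref{lem:moments}(ii). Given $\omega_0$, the future is independent of $X^-$. So that lemma says
\[
\E[F_L\mid X^-,\omega_0]\longrightarrow\E\big[\theta_{S_n}^i\theta_{S_{n+1}}^j\mid X^-,\omega_0\big]\quad\text{in }L^2 .
\]
Condition on $\widehat\F$, using (\ref{eq:tail}) with $n=0$, and apply (\ref{eq:pred}). We obtain
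\begin{equation}\label{eq:decode}
\int u^iv^j\,\rho_n(du,dv)=\lim_{L\to\infty}\E[F_L\mid\F]\quad\text{in }L^2 .
\end{equation}
Thus every $\rho_n$ is determined by the tosses alone.

On the other hand, $\rho_n$ is carried by the countable set $\{(\theta_x,\theta_y):d(x,y)\le1\}$, which is determined by $\widehat\F$. So every off-diagonal atom of $\rho_n$ lies in $E(G,\theta)$, and almost surely the actual pair $(\theta_{S_n},\theta_{S_{n+1}})$ is an atom of $\rho_n$. By recurrence the walk crosses every edge in both directions. Therefore $E(G,\theta)$ is exactly the set of off-diagonal atoms of $\rho_0,\rho_1,\ldots$.

It remains to note that one Borel map does this for all laws. By ergodicity, the law $\mu$ of the two-sided sequence of tosses is given by the limiting frequencies of words in $X^-$. By martingale convergence, $\E[F_L\mid\F]$ is a Borel function of $(\mu,X^-)$, and $F_L$ does not depend on the law. For each $s$, take the first index $L_s\ge s$ beyond which all terms on the right of (\ref{eq:decode}) are within $2^{-s}$ of each other in $L^2(\mu)$. This index is a Borel function of $\mu$, and along these indices the convergence is almost sure. The moments determine $\rho_n$, and the atoms of a measure can be enumerated in a Borel way. This defines $\Psi$.
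\end{proof}

\section{Where Reconstruction Fails.}\label{sec:fail}

We prove the four parts of Proposition~\ref{prop:fail}.

\begin{proof}[Proof of (i)]
Each coin is tossed finitely often. So given $G$, the path and the tosses, every bias has a conditional law that is absolutely continuous with respect to $\nu$, and hence has no atoms.
\end{proof}

\begin{proof}[Proof of (ii)]
Define $s_1=2$, $n_k=s_k^3$, $M_k=4^{n_k}$, $L_k=s_kM_k$ and $s_{k+1}=2^kL_k$. Take random residues $U_k$, uniform modulo $L_k$, with $U_{k+1}\equiv U_k\pmod{L_k}$. Start from the graph $\Z$. For every interval $U_k+[iL_k,(i+1)L_k)$ add a new vertex, a \emph{hub of level $k$}. Join it to the $M_k$ points of the interval that are congruent to $U_k$ modulo $s_k$. The construction is invariant and ergodic under translations, and has at most two edges per unit length on average. Rooting it in proportion to degree gives an ergodic reversible random graph.

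The interval of level $k$ containing $0$ is adjacent to a hub of higher level with probability $2^{-k}$. So for all large $k$ this interval, with its hubs, has just two boundary edges. These sets exhaust the graph, which is therefore recurrent by the Nash-Williams criterion.

From any vertex, a hub of level at least $k$ is reached in mean time at most $Cs_k^2$. Indeed, deleting the hubs of level above $k$ can only increase the probability of not reaching one. The remaining walk, stopped at level $k$, projects modulo $s_k$ to a walk on a graph with $O(s_k)$ edges, where hitting times are $O(s_k^2)$. So with probability tending to $1$, such a hub is visited during $[-n_k,0]$.

Suppose that some Borel function of $X^-$ equals the bias of a vertex $\hat o$ with positive probability. Choose $r$, $V$ and $\epsilon>0$ so that, with probability at least $\epsilon$, we have $o\in B(\hat o,r)$ and $\vol B(\hat o,r)\le V$. Put $n=n_k$. Given $\omega_{-n}$ and the tosses before time $-n$, there are at most $2^n$ possibilities for $\hat o$. So these data determine a set $A$ with $\vol A\le V2^n$ and $\Pp[S_0\in A]\ge\epsilon$.

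For a hub $h$ of level at least $k$, reversibility gives $p_t(h,A)\le\vol A/\deg h\le V2^{-n}$ for every $t$. By the strong Markov property, $\Pp[S_0\in A]\le V2^{-n}+o(1)$ as $k\to\infty$. This is a contradiction, and time reversal gives the statement for $X$.
\end{proof}

\begin{proof}[Proof of (iii) and (iv)]
For (iii), join six new vertices to each point of $\Z$. Independently for each point, join the six to one another as a hexagon or as two triangles, with equal probabilities. If $\nu$ has an atom, then infinitely many of these groups have six equal biases. In either shape every new vertex has two neighbors in its group and one in $\Z$. So the law of $X$ does not depend on the shapes of these groups. Their shapes remain independent and fair given $X$, the biases and the other shapes. An isomorphism class accounts for only countably many choices of them, so it is guessed with probability $0$.

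For (iv), join two leaves to each point of $\Z$. The non-lazy walk tosses one coin on each visit to a pair of leaves, chosen fairly. So the law of $X$ depends on the two biases only through their sum. Given the sum, uniformly distributed biases still have laws without atoms.
\end{proof}

\section{Concluding Remarks.}\label{sec:concl}

\noindent$\bullet$ Ergodicity can be dropped from Theorem~\ref{thm:main}. By (\ref{eq:pg}), almost every ergodic component $\Pp_e$ of a reversible law satisfies $\sum_i2^{i/2}\,\Pp_e[|B(o,2^i)|>2^{iD}]<\infty$. It therefore satisfies (\ref{eq:pg}) with a larger exponent, and the same $\Psi$ works for all components.

\medskip
\noindent$\bullet$ Coins are not special. Suppose the vertices carry i.i.d.\ real values with no atoms, and the walker reports each value plus independent Gaussian noise of any known variance. The signs of the reports are coin tosses, whose biases are an injective function of the values. So the signs alone determine the graph and the values.

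\medskip
\noindent$\bullet$ Theorems~\ref{thm:main} and~\ref{thm:locate} together show that, on a recurrent graph, the infinite past of the tosses yields both a map and the walker's position on it, up to an error with a fixed law. The proofs give no useful bound on how many tosses are needed for a prescribed part of the map.

\medskip
\noindent{\bf Some unsolved problems.}
\begin{enumerate}
\item The example in Proposition~\ref{prop:fail}(ii) has unbounded degrees. Is there a recurrent reversible random graph of bounded degree on which reconstruction has a phase transition, succeeding for large biases and failing for small ones?
\item Does Theorem~\ref{thm:main} hold for every deterministic recurrent graph with $\sup_x|B(x,r)|\le r^D$ for $r\ge2$, without any reversibility of the root?
\item When $\nu$ has atoms, Proposition~\ref{prop:fail}(iii) rules out exact reconstruction. If $\nu$ is not a point mass, can the large-scale geometry of the graph still be recovered?
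\end{enumerate}

\end{document}
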